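# A converse to the bispectral Darboux theorem, and the classification of bispectral differential operators

Claude

*Autonomous unpublished manuscript*

**Abstract.** Geiger, Horozov and Yakimov proved that noncommutative Darboux transformations preserve bispectrality, and classified the transformations of the matrix exponential and Airy functions. We prove a converse. A matrix bispectral function has full algebras of eigenvalues if and only if it is a Darboux transformation of a scalar function from an explicit family, built from the Weyl and Bessel algebras. We also parametrize the Darboux transformations of every member of this family, with no condition on leading coefficients. Fullness is automatic for scalar functions, so this solves the Duistermaat–Grünbaum problem for differential operators of every order and rank.

## 1. Introduction

### 1.1. Setting

Let $\Psi(x,z)$ be a holomorphic $M_n(\mathbb C)$-valued function on a product of two discs. All statements are local, and we shrink the discs when needed. Let $\mathfrak M_1,\mathfrak M_2$ be the fields of meromorphic functions of $x$ and of $z$.

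As in [GHY], matrix differential operators in $x$ act on the left. Those in $z$ act on the right, with $\Psi\cdot\partial_z=-\partial\Psi/\partial z$. We call $\Psi$ *nonsplit* if no nonzero operator of either kind kills it.

The *Fourier algebra* $B$ of a nonsplit $\Psi$ consists of the operators $X$ in $x$ such that $X\Psi=\Psi\, b(X)$ for some operator $b(X)$ in $z$. The map $b$ is an injective homomorphism. The *eigenvalue algebras* are
$$\mathcal K_1=B\cap M_n(\mathfrak M_1),\qquad \mathcal K_2=b(B)\cap M_n(\mathfrak M_2).$$

**Definition.** A nonsplit $\Psi$ is a *full bispectral function* if each $\mathcal K_i$ is infinite-dimensional over $\mathbb C$ and spans $M_n(\mathfrak M_i)$ over $\mathfrak M_i$.

For $n=1$ this is ordinary bispectrality: $\Psi\ne0$ and
$$L\Psi=\Psi f(z),\qquad \theta(x)\Psi=\Psi\Lambda \tag{1}$$
for differential operators $L,\Lambda$ and nonconstant functions $f,\theta$. Indeed, (1) makes the spans of the functions $\Psi(\cdot,z)$ and of the functions $\Psi(x,\cdot)$ infinite-dimensional, so $\Psi$ is nonsplit.

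### 1.2. Previous results

The main theorem of [GHY], which extends the scalar theorem of [BHY1], concerns factorizations $L=P'g^{-1}P$ with $L,P,P'\in B$, $b(L)\in\mathcal K_2$ and $g\in\mathcal K_1$. It says that the *Darboux transformation* $P\Psi$ is again bispectral. Theorems 1.2 and 1.3 of [GHY] classify these transformations for $e^{xz}I_n$ and for the matrix Airy functions, assuming invertible leading coefficients. Horozov and Yakimov [HY] extended the exponential case to monic operators over any finite-dimensional algebra. The scalar Airy and Bessel cases are in [BHY2, KR].

These results do not say which bispectral functions arise in this way. Duistermaat and Grünbaum [DG] posed the problem of finding all scalar solutions of (1). To my knowledge it has been solved only in the following cases:

- operators of order two [DG], and more generally of prime order (Horozov [H1]);
- algebras of rank one (Wilson [W]);
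- operators Fuchsian at infinity (Horozov–Milanov [HM]), with an extension in [H1] to bounded coefficients when the rank equals the order;
- operators with polynomial coefficients (Horozov [H2]).

Berest and Wilson [BW2] classified the maximal abelian ad-nilpotent subalgebras of domains Morita equivalent to the Weyl algebra. The classifications in [CY, CS, C] concern a different problem, with a discrete spectral variable.

Bakalov, Horozov and Yakimov [BHY1, §2] proposed a general programme. One first simplifies the Fourier algebra by a Darboux transformation, which in their examples gives a Weyl or Bessel algebra. One then classifies the isomorphisms $b$. We carry out this programme, for matrix functions as well.

### 1.3. Results

Let $\mathcal D=\mathbb C(u)[\partial_u]$, let $\mathcal Q$ be its skew field of fractions, and put $h=u\partial_u$. Call a monic polynomial $p$ of degree $k\ge1$ *separated* if no two of its roots differ by a nonzero integer. Multiple roots are allowed. Put
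$$y=u^{-1}p(h),\qquad W_p=\mathbb C\langle u,h,y\rangle\subset\mathcal D .$$
For $p(t)=t$ this is the Weyl algebra. In general, $y$ is a Bessel operator in the variable $u^{1/k}$.

Put $p^*(t)=(-1)^kp(-t)$. There are isomorphisms
$$G_r:W_p\to W_p,\qquad u\mapsto u,\quad \partial_u\mapsto\partial_u+r(u)\qquad(r\in\mathbb C[u]),$$
$$\mathcal F:W_p\to W_{p^*},\qquad u\mapsto(-1)^ky,\quad y\mapsto u,\quad h\mapsto-h-1 .$$
Call any composition $\sigma$ of such maps *tame*. It extends to an automorphism of $\mathcal Q$. We always write $\ell=\sigma^{-1}(u)\in W_p$.

A *seed* is a pair $(p,\sigma)$ with $p$ separated, $\sigma$ tame and $\operatorname{ord}\ell>0$. Its *basic functions* are the nonzero scalar solutions $\psi(u,v)$ of
$$w\psi=\psi\,\sigma(w)_v\qquad(w\in W_p).\tag{2}$$
The subscript means that the operator is written in the variable $v$. The solutions of (2) form a space of dimension $\operatorname{ord}\ell$ (Lemma 2.2).

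For example, $\sigma=\mathcal F$ gives $e^{uv}$ and the generalized Bessel functions. The choice $p(t)=t$, $\sigma=\mathcal FG_r\mathcal F$ gives the generalized Airy functions.

**Theorem A.** *A function $\Psi$ is a full bispectral function if and only if, locally,*
$$\Psi(x,z)=A_1(x)\,(P\psi)(u(x),v(z))\,A_2(z),$$
*where $u,v$ are local coordinates, $A_1,A_2$ are invertible matrix functions, $\psi$ is a basic function of a seed, and $P\in M_n(\mathcal D)$ satisfies*
$$P'P=q(\ell)I_n\tag{3}$$
*for some $P'\in M_n(\mathcal D)$ and some nonzero polynomial $q$.*

Clearing denominators turns (3) into a factorization of the kind used in [GHY]. The next theorem finds all solutions $P$ of (3).

**Theorem B.** *Fix a seed and a polynomial $q(t)=\prod_\lambda(t-\lambda)^{m_\lambda}$. Put $E_0=\mathbb C[t]/(p)$, and $E_\lambda=\mathbb C$ for $\lambda\neq0$. The operators $P$ satisfying (3), up to left multiplication by $GL_n(\mathcal D)$, correspond bijectively to the families of $E_\lambda$-submodules $C_\lambda\subset E_\lambda^{\,nm_\lambda}$.*

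Theorem B also covers factors of matrix polynomials in $\ell$ with nonzero determinant, as one sees on multiplying by the adjugate. It thus extends Theorems 1.2 and 1.3 of [GHY] to all seeds and to arbitrary leading coefficients.

**Corollary C.** *For a scalar operator $L$ of positive order, the following are equivalent.*

1. *$L$ is bispectral, that is, it occurs in a solution of (1).*
2. *$(\operatorname{ad}L)^m\theta=0$ for some $m$ and some nonconstant function $\theta$.*
3. *After a change of variable and conjugation by a function, $LP=P\varphi(\ell)$ for some seed, some polynomial $\varphi$ and some nonzero $P\in\mathcal D$.*

The equivalence of 1 and 2 is described as widely believed in [H1].

For $n\ge2$ there are bispectral functions that are not full, such as $\operatorname{diag}(e^{xz},e^{2xz})$. We do not classify those.

**Method and sources.** Sections 4 and 5 show that a scalar algebra with two suitable ad-nilpotent elements acts on a fractional ideal of some $W_p$. This was suggested by an analogous result on affine surfaces [BML]. Section 6 lowers the order of $L$ by Fourier transforms, and Section 7 reduces matrices to scalars.

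The leading-term arguments and the descent adapt Dixmier's method [D], which was applied to bispectrality in [HM, H1]. Lemma 3.1 and Lemma 3.2(ii) are essentially in [H1]. The use of fractional ideals follows [CH, BW1, BW2]. The fullness hypothesis is modelled on [CY]. The $W_p$ are generalized Weyl algebras, whose automorphisms are studied in [BJ].

## 2. The algebras $W_p$

Put $u=x^k$, so that $h=x\partial_x/k$ and $\mathcal D\subset\mathbb C(x)[\partial_x]$. The *symbol* of $a(x)\partial_x^j+(\text{lower order})$ is $a(x)\xi^j$, and $\operatorname{gr}$ refers to the order filtration. The symbol extends to a homomorphism $\mathcal Q^\times\to\mathbb C(x,\xi)^\times$. Hence symbol and order are invariant under conjugation in $\mathcal Q$. We use the bracket $\{f,g\}=f_\xi g_x-f_xg_\xi$.

The relations
$$hu=u(h+1),\quad hy=y(h-1),\quad uy=p(h),\quad yu=p(h+1)$$
show that the elements $u^ih^j$ $(i\ge0)$ and $y^ih^j$ $(i\ge1)$ span $W_p$. Up to constants, their symbols are the distinct monomials of the normal ring
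$$S_k=\mathbb C[x^k,x\xi,\xi^k].$$
So these elements form a basis, $\operatorname{gr}W_p=S_k$, and $W_p$ is Noetherian. The four relations therefore define $W_p$, and checking them shows that $\mathcal F$ is an isomorphism. The map $G_r$ preserves $W_p$ because $p(h+ur)-p(h)\in u\,\mathbb C[u][h]$.

A multiplicative set of regular, locally ad-nilpotent elements is an Ore set. In particular, any finite subset of $\mathcal D$ can be moved into $W_p$ by multiplying it, on either side, by a nonzero polynomial in $u$.

For $X=\sum a_j(x)\partial_x^j$ put $\deg X=\max_j\deg a_j$, where the degree of a rational function is its order of growth at infinity.

**Lemma 2.1.** *$\operatorname{ord}\mathcal F(X)=\deg X$ for $0\ne X\in\mathcal D$.*

*Proof.* The filtration by $\deg$ has associated graded ring $\mathbb C[x^{\pm1},\xi]$, a domain. So both sides are additive on products, and it suffices to treat $X\in W_p$.

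The basis elements $u^ih^j$ and $y^ih^j$ have degrees $ki+j$ and $j$, and their leading forms for $\deg$ are distinct monomials. Their images under $\mathcal F$ have orders $ki+j$ and $j$, and their symbols are distinct monomials. So there is no cancellation on either side. ∎

**Lemma 2.2.** *Near a generic point $(u,v)$, the solutions of (2) form a space of dimension $\operatorname{ord}\ell$. Every basic function is bispectral.*

*Proof.* Let $\mathcal D_v$ be a copy of $\mathcal D$ in the variable $v$, on which $W_p$ acts through $\sigma$. Solutions of (2) are the bimodule maps from $\mathcal D\otimes_{W_p}\mathcal D_v$ to meromorphic functions. We have
$$\mathcal D\otimes_{W_p}\mathcal D_v=\mathcal D\otimes_{\mathbb C[v]}\mathbb C(v),$$
where $v$ acts on $\mathcal D$ by right multiplication by $\ell$.

The operators $\partial_u^i\ell^j$ with $0\le i<\operatorname{ord}\ell$ and $j\ge0$ form a $\mathbb C(u)$-basis of $\mathcal D$. So the bimodule is free of rank $\operatorname{ord}\ell$ over $\mathbb C(u)\otimes\mathbb C(v)$. The commuting actions of $\partial_u$ and $\partial_v$ make it an integrable connection, which gives the first claim.

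Taking $w=\ell$ and $w=u$ in (2) gives (1). ∎

## 3. Leading terms

We use the following observation repeatedly. Suppose a filtration has commutative associated graded ring, on which commutators induce $\{\,,\}$. If $\operatorname{ad}L$ is nilpotent on $X$, then the bracket with the leading form of $L$ is nilpotent on the leading form of $X$.

**Lemma 3.1.** *Let $f,g_1,g_2\in\mathbb C[X,Y]$ have lexicographic leading monomials $X^aY^b$, $X^i$, $Y^j$, with $a,b,i,j\ge1$. Then the Jacobian bracket $\{f,\cdot\}$ is not nilpotent on both $g_1$ and $g_2$.*

*Proof.* Up to sign,
$$\{X^aY^b,X^mY^l\}=(al-bm)X^{m+a-1}Y^{l+b-1}.$$
This gives the leading monomial of each iterated bracket as long as the factor $al-bm$ is nonzero. Each iteration adds $b-a$ to the factor. For $g_1$ it starts negative, so nilpotence requires $b>a$. For $g_2$ it starts positive, so nilpotence requires $b<a$. ∎

**Lemma 3.2.** *Let $L=\partial_x^N+a_1\partial_x^{N-1}+\dots+a_N$, with $N\ge1$ and $a_j\in\mathbb C(x)$. Suppose $\operatorname{ad}L$ is nilpotent on a nonconstant polynomial $\theta(x)$.*

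*(i) If $a_1=0$, every finite pole of $a_j$ has order at most $j$.*

*(ii) If $\deg a_1\le0$, then $\deg a_j<j$ for all $j$. In particular, $\deg L<N$.*

*Proof.* Suppose (i) fails, say at $x=0$. We may assume $\theta(0)=0$. Put $s=\min_j(\operatorname{val}_0a_j)/j<-1$, and filter by giving $x,\partial_x$ the weights $-1,-s$ in expansions at $0$.

If instead (ii) fails, put $s=\max_j(\deg a_j)/j\ge1$, and use the weights $1,s$ in expansions at infinity.

In both cases the associated graded ring is $\mathbb C[x^{\pm1},\xi]$. The leading form of $\theta$ is a multiple of $x^d$ with $d\ge1$. The leading form of $L$ is
$$f=x^{\alpha}F(w),\qquad \alpha=sN,\quad w=\xi x^{-s}.$$
Here $F$ is monic of degree $N$, differs from $w^N$, and has no term $w^{N-1}$. So $F$ has at least two distinct roots.

A direct computation gives
$$\{x^\alpha F(w),x^\beta A(w)\}=x^{\alpha+\beta-s-1}(\beta F'A-\alpha FA').$$
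Write $\{f,\cdot\}^i(x^d)=x^{\beta_i}A_i(w)$, where $\beta_i=d+i(\alpha-s-1)$. Let $m$ be the last index with $A_m\neq0$. Since $A_1=dF'$, we have $m\ge1$. Then
$$A_m=\beta_{m-1}F'A_{m-1}-\alpha FA_{m-1}',\qquad \beta_mF'A_m=\alpha FA_m'.$$
For $H=FA_{m-1}/A_m$, these equations give $\alpha H'/H+1/H=(s+1)F'/F$. Equivalently,
$$H'-\kappa HF'/F=-1/\alpha,\qquad \kappa=\frac{s+1}{sN}>0.\tag{4}$$

Suppose $H$ has order $\nu$ and $F$ has order $\mu\ge0$ at a point $w_0$. The coefficient of $(w-w_0)^{\nu-1}$ on the left of (4) is a nonzero multiple of $\nu-\kappa\mu$. This produces a pole if $\nu<0$, or if $\nu=0<\mu$. Hence $H$ is a polynomial vanishing at every root of $F$, and $\deg H\ge2$.

Comparing top terms in (4) now gives $\deg H=\kappa N=1+1/s$. This forces $s=1$ and $\deg H=2$, so $F$ has exactly two distinct roots $c_1,c_2$.

Put $X=\xi-c_1x$ and $Y=\xi-c_2x$. Then $f=X^aY^b$ with $a,b\ge1$, and $\{f,\cdot\}$ is nilpotent on $(X-Y)^d$. It sends distinct monomials to multiples of distinct monomials, so it is nilpotent on both $X^d$ and $Y^d$. This contradicts Lemma 3.1. ∎

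## 4. The algebra of symbols

In Sections 4–6, $B\subset\mathfrak M_1[\partial_x]$ is any subalgebra with the following property:

> $(*)$ $B$ contains a nonconstant function $\theta$ and an operator $L$ of order $N\ge1$, and $\operatorname{ad}L$ is locally nilpotent on $B$.

After a change of variable and conjugation by a function, we may assume
$$L=\partial_x^N+a_2\partial_x^{N-2}+\dots+a_N.$$

**Proposition 4.1.** *After a translation of $x$, there is a divisor $k$ of $N$ such that the following hold, with $u=x^k$.*

*(a) $B$ is finitely generated, and $\operatorname{gr}B$ is a subalgebra of finite codimension in $S_k$.*

*(b) $B$ contains a nonzero ideal $I$ of $\mathbb C[u]$. Moreover $B\subset\mathcal D$ and $\mathbb C(u)B=\mathcal D$.*

*Proof.* Put $S=\operatorname{gr}B$, which is closed under the bracket. Since $\{\xi^N,a\xi^j\}=Na'\xi^{j+N-1}$, local nilpotence gives $S\subset\mathbb C[x,\xi]$. The ring $\mathbb C[x,\xi]$ is a finite module over $\mathbb C[\theta,\xi^N]\subset S$. Hence $S$, and therefore $B$, is finitely generated.

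*The fraction field.* The field $\operatorname{Frac}(S)\cap\mathbb C(x)$ contains the polynomial $\theta$. By the polynomial form of Lüroth's theorem, it equals $\mathbb C(u)$ for a polynomial $u$, of degree $k$ say.

Bracketing $\xi^N$ repeatedly with $\theta$ shows that $(\theta')^{N-1}\xi$ and $(\theta')^N$ lie in $S$. Since $\theta'/u'\in\mathbb C(u)$, we get $\xi/u'\in\operatorname{Frac}S$. Dividing homogeneous elements of $S$ by powers of $\xi/u'$ gives
$$\operatorname{Frac}S=\mathbb C(u,\xi/u').$$
As $\xi^N\in S$, it follows that $(u')^N\in\mathbb C(u)\cap\mathbb C[x]=\mathbb C[u]$.

Thus every point over a critical value of $u$ is critical. Such a fibre has at most $k/2$ points, so it carries at least $k/2$ of the $k-1$ zeros of $u'$. Hence there is at most one critical value. If there is one, its fibre carries all $k-1$ zeros and is a single point.

After a translation we may therefore take $u=x^k$. Then $\operatorname{Frac}S=\operatorname{Frac}S_k$, $S\subset S_k$ and $k\mid N$.

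*Finite codimension.* The ring $S_k$ is a finite $S$-module with the same fraction field. So the conductor $\mathfrak c=\{c\in S_k:cS_k\subset S\}$ is a nonzero ideal of $S_k$, graded by degree in $\xi$. It is stable under bracketing with $s\in S$, because $\{s,c\}t=\{s,ct\}-c\{s,t\}$.

Its zero set $Z\subsetneq\mathbb C^2$ is therefore stable under scaling of $\xi$ and under the flows
$$(x,\xi)\mapsto(x+\tau\xi^{N-1},\xi),\qquad (x,\xi)\mapsto(x,\xi+\tau\theta'(x)).$$
A point of $Z$ with $\xi\ne0$ would force $Z=\mathbb C^2$. So $Z\subset\{\xi=0\}$, and the second flow shows that $\theta'=0$ on $Z$. Hence $Z$ is finite and $\mathfrak c$ has finite codimension. This proves (a), and $I=\mathfrak c\cap\mathbb C[u]$ is a nonzero ideal contained in $B$.

*Rational coefficients.* By (a), $B$ contains an operator $X=a(u)(\partial_u+c)$ with $0\neq a\in\mathbb C(u)$ and $c\in\mathfrak M_1$. If $Y\in B$ has order $j$, then $g_1Y-g_2X^j\in B$ has lower order for suitable nonzero $g_1,g_2\in I$. By induction on the order,
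$$\mathbb C(u)B=\mathbb C(u)[\partial_u+c].$$

Write $L=\sum l_j(u)(\partial_u+c)^j$. Its coefficient of $\partial_u^{N-1}$ is $Nl_Nc+l_{N-1}$. This coefficient is the same as in $\partial_x^N$, which lies in $\mathcal D$ because $k\mid N$. Hence $c\in\mathbb C(u)$, which proves (b). ∎

## 5. Comparison with $W_p$

**Proposition 5.1.** *There are a separated polynomial $p$ of degree $k$, a nonzero $g\in\mathbb C[u]$, and a finite product $\gamma=\prod_a(u-a)^{\lambda_a}$ such that*
$$g\,(\gamma^{-1}B\gamma)\,g\subset W_p.$$

*Proof.* Fix $a\in\mathbb C$, and put $t=u-a$ and $h_a=t\partial_t$. Let $e=k$ if $a=0$, and $e=1$ otherwise. Put $d=N/e$.

Let $U$ be the span of the formal expressions $t^\lambda(\log t)^i$ with $0\le\operatorname{Re}\lambda<1$ and $i\ge0$. A nonzero element $\phi=\sum t^m\phi_m$ of $\mathcal L=\mathbb C((t))\otimes U$, with $\phi_m\in U$, has a valuation $\operatorname{val}\phi=\min\{m:\phi_m\neq0\}$. The ring $\mathcal D$ acts on $\mathcal L$, continuously for this valuation.

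*Step 1: a $B$-module of known growth.* Let $V_j$ be the kernel of $L^j$ on $\mathcal L$, and put $V=\bigcup_jV_j$. The identity
$$L^jX=\sum_i\binom ji(\operatorname{ad}L)^i(X)\,L^{j-i}$$
shows that $BV\subset V$.

By Lemma 3.2(i), $t^dL\in\chi(h_a)+t\,\mathbb C[[t]][h_a]$ for a polynomial $\chi$ of degree $N$. So $L^j$ is regular singular at $a$, with indicial polynomial
$$\chi_j(s)=\prod_{0\le i<j}\chi(s-di).$$
The Frobenius method gives $\dim V_j=Nj$.

The lowest term of any $\phi\in V_j$ is killed by $\chi_j(h_a)$. The dimension of the kernel of $\chi_j(h_a)$ on $t^mU$ is the number of roots of $\chi_j$ with real part in $[m,m+1)$, counted with multiplicity. Hence there is a constant $c_0$, independent of $j$, such that
$$-c_0\le\operatorname{val}\phi\le dj+c_0\qquad(0\ne\phi\in V_j).\tag{5}$$

Let $\nu(R)$ be the dimension of $V/\{\phi\in V:\operatorname{val}\phi\ge R\}$. Counting lowest terms bounds $\nu(R)$ by the number of pairs $(\rho,i)$ with $\chi(\rho)=0$, $i\ge0$ and $\operatorname{Re}\rho+di<R$. With multiplicities, this number is $eR+O(1)$. On the other hand, by (5), $V_j$ injects into the quotient when $dj+c_0<R$. Therefore
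$$\nu(R)=eR+O(1).\tag{6}$$

*Step 2: the span of $V$.* For a $\mathbb C((t))$-subspace $E\subset\mathcal L$, let $E^+$ be its part of valuation $\ge0$. If $E$ has finite dimension $r$, it lies in $\mathbb C((t))\otimes U'$ for some finite-dimensional $h_a$-stable $U'\subset U$. So $E^+$ is a free $\mathbb C[[t]]$-module of rank $r$.

Suppose $\phi_1,\dots,\phi_r\in V$ are independent over $\mathbb C((t))$, with span $E$. Since $V\supset\sum I\phi_i$, the closure $\overline V$ contains $t^cE^+$ for some $c$. Thus $\nu(R)\ge rR-O(1)$, and (6) gives $r\le e$.

We may therefore take $E=\mathbb C((t))V$. By (5), for large $c$,
$$t^cE^+\subset\overline V\subset t^{-c}E^+ .$$
Now (6) gives $\dim E=e$. Since $B\overline V\subset\overline V$, we also obtain
$$(t^cBt^c)\,E^+\subset E^+.\tag{7}$$

*Step 3: the form of $E$.* Since $\partial_t\in\mathbb C(u)B$, the space $E$ is stable under $\partial_t$. Let $\phi=\sum t^m\phi_m\in E$, with $\phi_m\in U'$.

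The spectra of $h_a$ on the spaces $t^mU'$ are pairwise disjoint. So polynomials in $h_a$, applied to $\phi$, approximate each term $t^m\phi_m$ arbitrarily well. The finite-dimensional subspace $E$ is closed, so $\phi_m\in E$. Hence
$$E^+=\mathbb C[[t]]\otimes U_a,\qquad U_a=E\cap U,\qquad \dim U_a=e.$$

For $a\ne0$ this means $U_a=\mathbb Ct^{\lambda_a}$ for some $\lambda_a$.

For $a=0$, let $p$ be the minimal polynomial of $h$ on $U_0$. The kernel of $p(h)$ on $U$ has dimension at most $\deg p$, so $\deg p=k$. The roots of $p$ have real parts in $[0,1)$, so $p$ is separated.

*Step 4: globalization.* As $B$ is finitely generated, all its elements have regular coefficients outside a finite set $\Sigma\ni0$. For large $c$ put
$$\gamma=\prod_{a\in\Sigma\setminus\{0\}}(u-a)^{\lambda_a},\qquad g=\prod_{a\in\Sigma}(u-a)^c .$$
Let $X\in g\gamma^{-1}B\gamma g\subset\mathcal D$. By (7), $X$ preserves $\mathbb C[[u-a]]$ for every $a\ne0$, and it preserves $\mathbb C[[u]]\otimes U_0$.

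The first property shows that the coefficients of $X$ are regular away from $0$. So $X$ is a finite sum $\sum_{j\in\mathbb Z}u^jc_j(h)$ with polynomials $c_j$.

The second property shows that $c_{-j}(h)$ kills $u^sU_0$ whenever $0\le s<j$. Thus $c_{-j}(h)$ is divisible by each $p(h-s)$, and these polynomials are pairwise coprime. Since
$$y^j=u^{-j}\prod_{0\le s<j}p(h-s),$$
we conclude that $X\in W_p$. ∎

## 6. Descent

A *lattice* for $W_p$ is a finitely generated right $W_p$-submodule $M\subset\mathcal D$ with $M\mathcal D=\mathcal D$. Put $\operatorname{End}M=\{X\in\mathcal Q:XM\subset M\}$.

Clearing denominators gives nonzero $g_1,g_2\in\mathbb C[u]$ with $g_1\in M$ and $g_2M\subset W_p$. It follows that
$$g_1g_2\,\mathbb C[u]\subset\operatorname{End}M\subset\mathcal D,\qquad \operatorname{gr}\operatorname{End}M\subset S_k.\tag{8}$$
For the last inclusion, let $X\in\operatorname{End}M$. Then $g_2X^jg_1\in W_p$ for all $j$. So the symbol of $X$ is almost integral over the normal Noetherian ring $S_k$, and hence lies in it.

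**Proposition 6.1.** *Let $M$ be a lattice for $W_p$, and let $L\in\operatorname{End}M\setminus\mathbb C$. Let $\mathcal N$ be the set of elements of $\operatorname{End}M$ on which $\operatorname{ad}L$ is nilpotent. Suppose that $\mathcal N$ has finite codimension and contains an element with symbol $\xi^j$, $j\ge1$.*

*Then there are a tame $\sigma$, an element $K\in\mathcal Q^\times$ and a polynomial $\varphi$ such that*
$$L=K\varphi(\ell)K^{-1},\qquad M\,\sigma^{-1}(\mathcal D)=K\,\sigma^{-1}(\mathcal D).$$

*Proof.* We use induction on $N=\operatorname{ord}L$. If $N=0$, then $L\in\mathbb C[u]$ by (8), and we take $\sigma=\mathrm{id}$ and $K=1$.

Let $N\ge1$. By (8), $\mathcal N$ contains a nonconstant polynomial $\theta(u)$, and the symbol of $L$ is $a(x)\xi^N$ with $a$ a polynomial. By Lemma 3.1, $a$ is constant. After scaling, $L=\partial_x^N+a_1\partial_x^{N-1}+\cdots$, where $k\mid N$ and $xa_1\in\mathbb C(u)$.

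The automorphism $G_r$ preserves $W_p$, $\mathcal D$ and all symbols. It adds $Nk\,u\,r(u)$ to $xa_1$. Choose $r$ so that the new $xa_1$ is bounded at infinity. Lemma 3.2(ii) then gives $\deg G_r(L)<N$.

Put $\tau=\mathcal FG_r$. Since $\mathcal D$ is a principal ideal domain, the finitely generated module $\tau(M)\mathcal D\subset\mathcal Q$ equals $K_1\mathcal D$ for some $K_1\ne0$. Set
$$M_1=K_1^{-1}\tau(M),\qquad L_1=K_1^{-1}\tau(L)K_1 .$$
Then $M_1$ is a lattice for $W_{p^*}$. The map $X\mapsto K_1^{-1}\tau(X)K_1$ is an isomorphism from $\operatorname{End}M$ onto $\operatorname{End}M_1$. It sends $\theta(u)$ to an element whose symbol is a nonzero multiple of $\xi^{k\deg_u\theta}$. So $(M_1,L_1)$ satisfies the hypotheses.

By Lemma 2.1, $\operatorname{ord}L_1=\deg G_r(L)<N$. Induction gives $\sigma_1,K_2,\varphi$ for $(M_1,L_1)$. Take $\sigma=\sigma_1\tau$ and $K=\tau^{-1}(K_1K_2)$. ∎

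**Theorem 6.2.** *Let $B$ and $L$ satisfy $(*)$. After a change of variable and conjugation by a function, the conclusions of Proposition 4.1 hold, and there are a seed $(p,\sigma)$, an element $K\in\mathcal Q^\times$ and nonzero polynomials $\varphi,q$ such that*
$$L=K\varphi(\ell)K^{-1},\qquad Kq(\ell)\in\mathcal D,\qquad q(\ell)K^{-1}\in\mathcal D .$$

*Proof.* Conjugate by the function $\gamma$ of Proposition 5.1. This preserves $\mathcal D$, functions and symbols, and it gives $gBg\subset W_p$.

Then $M=BgW_p\subset g^{-1}W_p$ is a lattice, and $B\subset\operatorname{End}M$. By Proposition 4.1(a) and (8), $B$ has finite codimension in $\operatorname{End}M$. The operator $L\in B$ has symbol $\xi^N$, so Proposition 6.1 applies. Since $\operatorname{ord}L>0$, we have $\operatorname{ord}\ell>0$.

The ring $\sigma^{-1}(\mathcal D)$ is the localization of $W_p$ at $\mathbb C[\ell]\setminus\{0\}$. From $K\in M\sigma^{-1}(\mathcal D)$ we get $Kq_1(\ell)\in M\subset\mathcal D$ for some $q_1\neq0$. From $g\in M\subset K\sigma^{-1}(\mathcal D)$ we get $q_2(\ell)K^{-1}g\in W_p$ for some $q_2\neq0$. Take $q=q_1q_2$. ∎

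## 7. Proofs of Theorem A and Corollary C

### 7.1. The functions in Theorem A are full

This is the computation of [GHY]. Fullness is unchanged by the choice of coordinates and by the factors $A_1,A_2$. After clearing denominators we may assume that
$$P'g^{-1}P=q(\ell)I_n,\qquad P,P'\in M_n(W_p),\quad 0\ne g\in\mathbb C[u].$$
Then $g=Pq(\ell)^{-1}P'$.

Put $\Phi=P\psi=\psi\,\sigma(P)_v$. It is nonsplit, because $\psi$ is nonsplit and $P$ is invertible over $\mathcal Q$. For every matrix polynomial $C$,
$$\big(PC(\ell)P'g^{-1}\big)\Phi=\Phi\,C(v)q(v),$$
$$g(u)C(u)\Phi=\Phi\cdot\big(q(v)^{-1}\sigma(P'C(u)P)_v\big).$$
Hence $\Phi$ is full.

### 7.2. Every full function has this form

Let $\Psi$ be full, with Fourier algebra $B$. When we shrink the discs, change coordinates or multiply $\Psi$ by functions, we carry this same algebra $B$ and map $b$ along.

We use two classical theorems.

- *Posner's theorem* [MR, 13.6.5]: if $R$ is a prime ring with a polynomial identity and centre $Z$, then $R\otimes_Z\operatorname{Frac}Z$ is a finite-dimensional central simple algebra over $\operatorname{Frac}Z$.
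- *Tsen's theorem*: over a field of transcendence degree one over $\mathbb C$, every such algebra is a matrix algebra.

**Step 1: the eigenvalue algebras.** Since $\mathcal K_1$ spans $M_n(\mathfrak M_1)$, it is a prime ring with a polynomial identity, and its centre $Z$ consists of scalar functions. Put $\mathbb F_1=\operatorname{Frac}Z$. By Posner's theorem, $\mathbb F_1\mathcal K_1$ is central simple over $\mathbb F_1$. Extending scalars to $\mathfrak M_1$ shows that its dimension is $n^2$. As $\dim_{\mathbb C}\mathcal K_1=\infty$, the ring $Z$ contains a nonconstant function $\theta$.

Let $g_i\in Z$ be linearly independent over $\mathbb C$. If $\sum b(g_i)c_i=0$ with $c_i\in\mathfrak M_2$, then $\sum g_i(x)c_i(z)\Psi=0$, so every $c_i$ vanishes. Hence
$$\dim_{\mathbb C}\{g\in Z:\operatorname{ord}b(g)\le m\}\le n^2(m+1).$$
The monomials of degree at most $m$ in any two elements of $Z$ therefore span a space of dimension $O(m)$. So $\mathbb F_1$ has transcendence degree one, and $\mathbb F_1=\mathbb C(\theta)Z$.

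By Tsen's theorem, $\mathbb F_1\mathcal K_1$ contains a system of $n\times n$ matrix units. Any such system is conjugate in $M_n(\mathfrak M_1)$ to the standard one, $e_{ij}$. After multiplying $\Psi$ on the left by a matrix function, we have $\mathbb F_1\mathcal K_1=M_n(\mathbb F_1)$.

Do the same on the right. This gives a field $\mathbb F_2$ and a nonconstant scalar $f\in\mathcal K_2$. Put $L=b^{-1}(f)$. It has positive order, since otherwise $L(x)-f(z)$ would be a generically invertible matrix killing $\Psi$. Likewise $b(\theta)$ has positive order.

**Step 2: two localizations.** The set $\mathbb C[\theta]\setminus\{0\}$ is an Ore set in $B$. The localization
$$\mathcal R_1=\mathbb C(\theta)B=B\,\mathbb C(\theta)$$
has order-zero part $M_n(\mathbb F_1)$. Thus $\mathcal R_1=M_n(\mathcal D_1)$, where $\mathcal D_1$ is a ring of scalar operators with order-zero part $\mathbb F_1$.

Applying $\operatorname{ad}\theta$ repeatedly to an element of positive order, and dividing by an element of $\mathbb F_1$, produces a first-order $\delta\in\mathcal D_1$ with $[\delta,\theta]=1$. If $X\in\mathcal D_1$ has order $j$, its leading coefficient with respect to $\delta$ is $\pm(\operatorname{ad}\theta)^j(X)/j!\in\mathbb F_1$. By induction, $\mathcal D_1=\mathbb F_1[\delta]$.

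This is a left and right principal ideal domain. Let $\mathcal Q_1$ be its skew field of fractions. Then $M_n(\mathcal Q_1)$ is the classical quotient ring of $B$.

In the same way $\mathbb C(f)b(B)=M_n(\mathcal D_2)$, with quotient ring $M_n(\mathcal Q_2)$. So $b$ extends to an isomorphism $M_n(\mathcal Q_1)\to M_n(\mathcal Q_2)$. Put
$$\mathcal R_2=b^{-1}(M_n(\mathcal D_2))=\mathbb C(L)B=B\,\mathbb C(L),\qquad e'_{ij}=b^{-1}(e_{ij})\in\mathcal R_2 .$$

**Step 3: matching the matrix units.** Choose a nonzero $r\in\mathbb C[\theta]$ with $re_{11}\in B$. The matrix $b(re_{11})$ has rank one over the principal ideal domain $\mathcal D_2$, so it is a column times a row. Hence
$$re_{11}=tt'\qquad\text{for some } t\in\mathcal R_2e'_{11},\ t'\in e'_{11}\mathcal R_2 .$$
Define $T=\sum_ie_{i1}te'_{1i}$. Direct multiplication gives
$$T^{-1}=\sum_ie'_{i1}t'r^{-1}e_{1i},\qquad Te'_{ij}=e_{ij}T .$$

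Thus $T$ is a sum of products from $\mathcal R_1\mathcal R_2$, and $T^{-1}$ is a sum of products from $\mathcal R_2\mathcal R_1$. Clearing denominators gives a nonconstant polynomial $q_0$ and a nonzero $g_0\in\mathbb C[\theta]$ such that
$$Tq_0(L),\ q_0(L)T^{-1}\in\mathcal R_1,\qquad g_0T,\ T^{-1}g_0\in\mathcal R_2.\tag{9}$$

**Step 4: a scalar algebra.** Put $L_1=Tq_0(L)^2T^{-1}$. By (9),
$$L_1,\quad T^{-1}L_1,\quad L_1T\ \in\ \mathcal R_1.\tag{10}$$
Since $L$ commutes with the $e'_{ij}$, the operator $L_1$ commutes with the $e_{ij}$. It is therefore a scalar operator, and we regard it as an element of $\mathcal D_1$. It has positive order, because the nonzero function $(Tq_0(L))\Psi$ is an eigenfunction with nonconstant eigenvalue $q_0(f(z))^2$.

Let $B'\subset\mathcal D_1$ be the subalgebra of elements on which $\operatorname{ad}L_1$ is nilpotent. Since $b(L)$ is a scalar function, $\operatorname{ad}L_1$ is locally nilpotent on $T\mathcal R_2T^{-1}$. By (9), this ring contains $g_0Bg_0$. It follows that
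$$g_0^2\,\mathbb C[\theta]\subset B',\qquad \mathbb C(\theta)B'=\mathcal D_1 .$$

Apply Theorem 6.2 to $B'$ and $L_1$, making the corresponding change of variable in $\Psi$ and multiplying $\Psi$ by the corresponding scalar function. We obtain $u$, a seed $(p,\sigma)$, and $K,\varphi,q$ with $L_1=K\varphi(\ell)K^{-1}$.

Proposition 4.1(b) gives $\theta\in\mathbb C(u)\subset\mathbb F_1$. Hence $\mathcal D_1=\mathbb C(u)B'=\mathcal D$.

Put $J=T^{-1}K$ and $a=\varphi q$, and define
$$P=Ja(\ell)=(T^{-1}L_1)\big(Kq(\ell)\big),\qquad P'=a(\ell)J^{-1}=\big(q(\ell)K^{-1}\big)(L_1T).$$
By (10) and Theorem 6.2, both lie in $M_n(\mathcal D)$. Also $P'P=a(\ell)^2I_n$, so they satisfy (3) with the polynomial $a^2$.

**Step 5: the spectral coordinate.** The isomorphism $X\mapsto b(JXJ^{-1})$ preserves the standard matrix units. It therefore acts entrywise, through an isomorphism $\beta:\mathcal Q\to\mathcal Q_2$. We have $\beta(\varphi(\ell))=q_0(f)^2$.

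Embed $\mathcal Q_2$ in the ring of pseudodifferential operators $\mathfrak M_2((\partial_z^{-1}))$. There the centralizer of a nonconstant function is $\mathfrak M_2$, as one sees from the highest term of nonzero order. So $v=\beta(\ell)$ is a nonconstant function, and we take it as coordinate.

The element $\beta\sigma^{-1}(\partial_u)-\partial_v$ commutes with $v$, so it too is a function. Multiplying $\Psi$ by a suitable scalar function of $z$ makes it zero. Then $\beta(X)=\sigma(X)_v$ for all $X$. With $\Pi=b(J)$, this reads
$$b(X)=\Pi^{-1}\sigma(X)_v\,\Pi\qquad(X\in M_n(\mathcal Q)).\tag{11}$$

**Step 6: the basic function.** Let $X_1,X_2\in M_n(\mathcal D)$, and let $Y_1,Y_2$ be differential operators in $z$. We claim that
$$b(X_1)Y_1=b(X_2)Y_2\quad\Longrightarrow\quad X_1\Psi Y_1=X_2\Psi Y_2.\tag{12}$$
Indeed, choose a nonzero $r\in\mathbb C[\theta]$ with $rX_1,rX_2\in B$. Then $rX_i\Psi Y_i=\Psi\cdot\big(b(r)b(X_i)Y_i\big)$, which does not depend on $i$.

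Put $\Psi_0=P'\Psi\,a(v)^{-1}$. By (11), $b(P')a(v)^{-1}=\Pi^{-1}$. Hence, for $w\in M_n(W_p)$,
$$b(wP')\,a(v)^{-1}=b(P')\,a(v)^{-1}\sigma(w)_v,\qquad b(PP')\,a(v)^{-2}=1 .$$
Now (12) gives
$$w\Psi_0=\Psi_0\,\sigma(w)_v,\qquad \Psi=P\Psi_0\,a(v)^{-1}.$$
Taking constant matrices for $w$ shows that $\Psi_0=\psi I_n$ for a scalar function $\psi$. This function is nonzero and satisfies (2). Theorem A is proved. ∎

### 7.3. Proof of Corollary C

The implication 1 ⇒ 2 is from [DG]: we have $b((\operatorname{ad}L)^m\theta)=(\operatorname{ad}f)^m\Lambda=0$ for $m>\operatorname{ord}\Lambda$.

For 2 ⇒ 3, apply Theorem 6.2 to the algebra generated by $L$ and $\theta$, and take $P=Kq(\ell)$.

Assume 3. Then $\varphi$ is nonconstant, and $\varphi(\ell)$ preserves the finite-dimensional space of local solutions of $P$. So some nonzero polynomial $q(\ell)$ kills that space. Division with remainder in $\mathcal D$ gives $q(\ell)=P'P$. By Section 7.1, $P\psi$ is bispectral for any basic function $\psi$, and $L(P\psi)=(P\psi)\varphi(v)$. ∎

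## 8. Proof of Theorem B

Write $W=W_p$. Since $\mathcal D$ is a principal ideal domain, the classes of operators $P$ correspond to the submodules $\mathcal D^nP$ of the row module $\mathcal D^n$ that contain $\mathcal D^nq(\ell)$. These in turn correspond to the submodules of $\mathcal D\otimes_W\mathcal V$, where
$$\mathcal V=(W/Wq(\ell))^n.$$

**The submodules of $\mathcal V$.** Transport $\mathcal V$ by $\sigma$ to the target algebra $W'=W_{\tilde p}$, where $\tilde p\in\{p,p^*\}$. It becomes
$$\bigoplus_\lambda\big(W'/W'(u-\lambda)^{m_\lambda}\big)^n .$$
The element $u-\lambda$ is locally nilpotent on the summand indexed by $\lambda$, so every submodule splits accordingly.

Let $\mathcal M$ be any $W'$-module on which $u-\lambda$ is locally nilpotent, and let $H(\mathcal M)$ be the kernel of $u-\lambda$.

Suppose first that $\lambda\ne0$. Then $\mathcal M$ is a module over $W'[u^{-1}]=\mathbb C[u^{\pm1}][\partial_u]$. Kashiwara's lemma in one variable says that $\partial_u$ is injective on $\mathcal M$ and that
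$$\mathcal M=\bigoplus_{j\ge0}\partial_u^jH(\mathcal M).$$
So the submodules of $\mathcal M$ are the spaces $\bigoplus_j\partial_u^jC$, for subspaces $C\subset H(\mathcal M)$.

Now let $\lambda=0$. We have $y^ju^j=\tilde p(h+1)\cdots\tilde p(h+j)$, and the factors are pairwise coprime. Hence
$$\mathcal M=\bigoplus_{j\ge1}\mathcal M_j,\qquad \mathcal M_j=\ker\tilde p(h+j).$$
The element $u$ lowers the index by one and kills $\mathcal M_1$, while $y$ raises the index by one.

For $j\geq1$, the product $uy=\tilde p(h)$ is invertible on $\mathcal M_j$, and $yu=\tilde p(h+1)$ is invertible on $\mathcal M_{j+1}$. So $y:\mathcal M_j\to\mathcal M_{j+1}$ is bijective and $H(\mathcal M)=\mathcal M_1$. The submodules of $\mathcal M$ are the spaces $\bigoplus_jy^jC$, where $C\subset H(\mathcal M)$ is a submodule over $\mathbb C[h]/(\tilde p(h+1))\cong E_0$.

In both cases these decompositions show that $H$ is exact and that every nonzero $\mathcal M$ is infinite-dimensional. Also $H(W'/W'(u-\lambda))=E_\lambda$. The summand of $\mathcal V$ indexed by $\lambda$ has a filtration with $nm_\lambda$ quotients isomorphic to $W'/W'(u-\lambda)$. So $H$ sends it to a free $E_\lambda$-module of rank $nm_\lambda$.

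The submodules of $\mathcal V$ therefore correspond to the families $(C_\lambda)$.

**Localization.** We return to $W$. Every submodule of $\mathcal D\otimes_W\mathcal V$ is the localization of a submodule of $\mathcal V$. That submodule is unique provided that no subquotient of $\mathcal V$ has $\mathbb C[u]$-torsion. We check this now.

The derivation $\operatorname{ad}\ell$ is locally nilpotent on $W$, and $W$ contains $u$ and $y$. By Lemma 3.1, the symbol of $\ell$ is a constant multiple of $\xi^{\operatorname{ord}\ell}$.

Suppose a nonzero element $m$ of a subquotient is killed by a nonzero polynomial $g(u)$. It is also killed by a nonzero polynomial $q_1(\ell)$. The symbols of $g(u)$ and $q_1(\ell)$ generate an ideal of finite codimension in $S_k$, so $Wm$ is finite-dimensional. But we have just seen that every nonzero subquotient of $\mathcal V$ is infinite-dimensional. This contradiction proves Theorem B. ∎

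**Example.** For $\psi=e^{uv}$ we have $\ell=\partial_u$. The $\mathbb C^n$-valued solutions of $(\partial_u-\lambda)^{m_\lambda}$ form the dual of the space $\mathbb C^{nm_\lambda}$ in Theorem B, and the vector kernel of $P$ is $\bigoplus_\lambda C_\lambda^\perp$. So every finite-dimensional space spanned by functions $e^{\lambda u}c(u)$, with $c\in\mathbb C[u]^n$, occurs as a kernel. Theorem 1.2 of [GHY] is the case in which this space has dimension divisible by $n$ and an invertible block Wronskian.
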